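\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shP}{\mathscr{P}}
\newcommand{\shS}{\mathscr{S}}
\newcommand{\Ct}{\tilde{C}}
\newcommand{\Dt}{\tilde{D}}
\newcommand{\Bt}{\tilde{B}}
\newcommand{\Gt}{\tilde{\Gamma}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

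\title{Curves of small genus on surfaces with moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J29, 32Q45, 14J60}
\keywords{Surface of general type, Lang's conjecture, Algebraic hyperbolicity,
Bogomolov inequality, Foliation, Field of definition}

\begin{abstract}
Let $X$ be a minimal complex surface of general type that cannot be defined over a
field of transcendence degree at most $2c_2/c_1^2-1$. We prove that the canonical
degree of a curve on $X$ is bounded linearly in terms of its geometric genus, so that
$X$ has only finitely many rational and elliptic curves. In particular, the geometric
Lang conjecture holds for a very general surface in every component of the moduli
space that has dimension at least $3$ and $c_1^2\geq 7$. The proof applies Bogomolov's
inequality to the sheaf of absolute derivations of $X$.
\end{abstract}
\maketitle

\section{Introduction}

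Lang conjectured that a surface of general type contains only finitely many rational
and elliptic curves \cite{Lang}. We prove this, together with a linear bound for the
degree of curves of any genus, for all surfaces that depend on more than a few
transcendental parameters.

\subsection{Background}

Our starting point is the family of hypersurface sections of a smooth projective
variety. Schnell's duality theorem \cite{Schnell} grew out of the study of this
family. It belongs to a circle of ideas in which algebraic cycles on one fiber are
controlled by differentiating with respect to the parameters. The method usually needs
most of the parameters. Nori's connectivity theorem \cite{Nori}, for instance, concerns
the complete family, and its extension by Otwinowska \cite{Otw} concerns subfamilies of
small codimension. We show that for the genus of curves on surfaces, a bounded
\emph{number} of parameters is enough, and that no ambient variety is needed.

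Let $X$ be a minimal smooth complex projective surface of general type, with Chern
numbers $c_1^2$ and $c_2$. We call $X$ \emph{algebraically quasi-hyperbolic} if there
is a constant $A$ such that
\[
	K_X\cdot C\leq A\,\bigl(g(C)+1\bigr)
\]
for every integral curve $C\subseteq X$, where $g(C)$ is the geometric genus. The
curves of a given genus then form a bounded family. Since curves of genus $0$ or $1$
cannot move on $X$, there are only finitely many of them. Let $\tau(X)$ be the
smallest transcendence degree over $\QQ$ of a subfield of $\CC$ over which $X$ can be
defined.

\begin{theorem*}
If $\tau(X)>2c_2/c_1^2-1$, then $X$ is algebraically quasi-hyperbolic. In particular,
$X$ contains only finitely many rational and elliptic curves.
\end{theorem*}

Earlier results are of two kinds. Those of the first kind restrict the invariants of
$X$. Bogomolov \cite{Bog} proved that curves of given genus are bounded when
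$c_1^2>c_2$, and Miyaoka \cite{Miy08} gave an explicit linear bound in that range;
Lu \cite{Lu} treated surfaces of maximal Albanese dimension. Those of the second kind
concern the very general member of a particular complete family. For hypersurfaces and
complete intersections they are due to Clemens, Ein, Xu, Voisin, and Coskun and Riedl
\cite{Cle,Ein,Xu,Voi,CR}; see \cite{BP} for recent work, and \cite{HI} for surfaces in
toric threefolds. The theorem above applies to arbitrary families, with arbitrary
Chern numbers.

\subsection{Summary of the paper}

Suppose that $X$ is defined over an algebraically closed field $K$, and contains
curves $C_i$ whose genus is negligible compared with their degree. We work with the
sheaf $E$ of derivations of $\shO_X$ that are allowed to act nontrivially on $K$. It
has the same Chern classes as the tangent bundle, but its rank is $2+\trdeg K$. Each
curve $C_i$ gives a very negative quotient of $E$ along that curve.

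In \S\ref{subsec:modif}, we modify $E$ by a small amount along many of the $C_i$ in
succession. If the rank is large, the result violates Bogomolov's inequality. The
destabilizing subsheaf has corank at most $1+2c_2/c_1^2$, and is tangent to infinitely
many $C_i$ (\S\ref{subsec:bog}). These curves are therefore cut out by functions in a
subfield of small transcendence degree (\S\ref{subsec:integrals}). In
\S\ref{subsec:small}--\ref{subsec:proof}, we deduce that $X$ itself descends to a
field of small transcendence degree.

Several of the ideas come from earlier work. Differentiating the ground field goes
back to the proofs of the geometric Mordell conjecture by Manin and Grauert, and $E$
is also the bundle used in \cite{Cle,Ein,Voi}. Modifications with fractional weights
are modeled on Miyaoka's orbibundles \cite{Miy08}, which have rank two. Jouanolou's
theorem \cite{Jou} enters as it does in \cite{Bog}. The estimate for leaves in
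\S\ref{subsec:proof} follows the method of Bost \cite{Bost} and of Bogomolov and
McQuillan \cite{BM}. Hodge modules are not used.

\subsection{Applications}

The surfaces that are not algebraically quasi-hyperbolic lie in countably many
subvarieties of the moduli space, each of dimension at most $2c_2/c_1^2-1\leq 81$.
Comparing this with the expected number of moduli, we obtain Lang's conjecture for a
very general surface in any component of dimension at least $3$ when $c_1^2\geq 7$,
and of dimension at least $2$ when $c_1^2\geq 25$ (\S\ref{subsec:moduli}). For smooth
surfaces of degree $d\geq 14$ in $\PP^3$, and for hypersurface sections of large degree
of any smooth threefold, all possible exceptions lie on countably many \emph{curves} in
the moduli space (\S\ref{subsec:hyp}).

We do not prove Lang's conjecture in full. Surfaces with very few moduli, and in
particular surfaces over number fields, remain open. The constant $A$ is not effective,
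and we prove nothing about transcendental entire curves.

\section{Derivations tangent to curves}

Let $k\subseteq K\subseteq\CC$ be algebraically closed fields, with $\trdeg(K/k)$
finite. Let $X$ be a minimal surface of general type over $K$, and let $H$ be its
canonical divisor, which is nef and big. In this section and the next, we assume given
a sequence of integral curves $C_i\subseteq X$, of geometric genus $g_i$ and degree
$d_i=H\cdot C_i>0$, with
\[
	(g_i+1)/d_i\longrightarrow 0.
\]
We write $f_i\colon\Ct_i\to X$ for the map from the normalization, and we pass to
subsequences freely. Since $d_i\to\infty$, a proper closed subset of $X$ contains $C_i$
for only finitely many $i$. Since $H$ is big, every line bundle on $X$ has degree
$O(d_i)$ on $C_i$.

\subsection{Absolute derivations}

Put $\Theta=\Der_k(K)$, and let $E$ and $E_i$ be the sheaves of $k$-linear derivations
of $\shO_X$ and of $\shO_{\Ct_i}$. They are locally free, and there are exact sequences
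\[
	0\to T_X\to E\to\Theta\otimes_K\shO_X\to 0,\qquad
	0\to T_{\Ct_i}\to E_i\to\Theta\otimes_K\shO_{\Ct_i}\to 0.
\]
Thus $E_i\to f_i^*E$ has the same cokernel as $T_{\Ct_i}\to f_i^*T_X$. Let $N_i$ be
this cokernel modulo torsion. It is a line bundle, it is a quotient of $f_i^*E$, and
\begin{equation}\label{eq:N}
	\deg N_i\leq 2g_i-2-d_i=-(1-o(1))\,d_i.
\end{equation}
A section or subsheaf of $E$ is \emph{tangent to $C_i$} if it maps to zero in $N_i$.
Equivalently, it preserves the ideal of $C_i$ at the generic point.

We use slopes with respect to movable curve classes on smooth projective varieties,
and we need the following facts from \cite{GKP}. Torsion-free sheaves have
Harder--Narasimhan filtrations. The maximal and minimal slopes are additive for tensor
products modulo torsion. On a surface, a semistable torsion-free sheaf $G$ satisfies
Bogomolov's inequality $2\ch_2(G)\leq c_1(G)^2/\rk G$.

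Degrees on $X$ are taken with respect to $H$. By Miyaoka's generic semipositivity
theorem \cite{Miy87}, every subsheaf of $T_X$ has degree at most $0$. Since
$\deg E=-H^2$, it follows that
\begin{equation}\label{eq:slopes}
	\deg\shF\leq 0\quad\text{and}\quad\deg(E/\shF)\geq -H^2
	\qquad\text{for every subsheaf $\shF\subseteq E$.}
\end{equation}

\subsection{Fractional modifications}\label{subsec:modif}

A \emph{cover} is a generically finite morphism $\pi\colon Y\to X$ from a smooth
connected projective surface. Degrees on $Y$ are taken with respect to $\pi^*H$. In this
subsection and the next, \emph{all intersection numbers on a cover, including $X$
itself, are divided by $c_1^2\cdot\deg\pi$.} They are then unchanged by pullback. With
$c=c_2/c_1^2$, we have
\[
	H^2=1,\qquad \deg E=-1,\qquad 2\ch_2(E)=1-2c.
\]
We write $\bar d_i=d_i/c_1^2$ for the normalized degree of $C_i$.

\begin{lemma}\label{lem:modif}
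Let $\pi\colon Y\to X$ be a cover, let $V\subseteq\pi^*E$ be a locally free subsheaf of
full rank, and let $\varepsilon>0$. Put $n_i=\lceil\bar d_i/\varepsilon\rceil$. For all
large $i$, there are a cover $Y'\to Y\to X$ and a locally free subsheaf
$V'\subseteq V_{Y'}$ with the following properties.
\begin{enumerate}
\item[(a)] $2\ch_2(V')\geq 2\ch_2(V)+2\varepsilon-2\varepsilon^2$.
\item[(b)] Outside the preimage of $C_i$, we have $V'=V_{Y'}$.
\item[(c)] Let $\shO$ be the local ring of a curve on $Y'$ that dominates $C_i$. The
ideal of $C_i$ generates an ideal of the form $\mathfrak a^{n_i}$ in $\shO$, and
$V'\otimes\shO$ is the kernel of $E\otimes\shO\to N_i\otimes\shO/\mathfrak a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma\subseteq Y$ be the union of the curves that dominate $C_i$. For large $i$,
the map $\pi$ is \'etale and $V=\pi^*E$ at the generic points of $\Gamma$. Blow up
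singular points of $\Gamma$, of multiplicities $m_j\geq 2$, until the strict transform
$\Gt\subseteq\tilde Y$ is smooth. The curve $\Gt$ has at most $\deg\pi$ components, and
$m_j^2\leq 2m_j(m_j-1)$. The adjunction formula therefore gives
\[
	\Gt^2\geq\Gamma^2-2\bigl(\Gamma^2+K_Y\cdot\Gamma+O(1)\bigr).
\]
We have $\Gamma^2\leq\bar d_i^2$ by the Hodge index theorem, and $K_Y\cdot\Gamma=O(d_i)$
because $\pi^*H$ is big. Hence $\Gt^2\geq-\bar d_i^2-O(d_i)$, where the implied constant
depends on $Y$.

The image of $V|_{\Gt}$ in the pullback of $N_i$ is a line bundle $M$ on $\Gt$. By
\eqref{eq:N}, its normalized degree is at most $-(1-o(1))\bar d_i$. Cover $\tilde Y$ by
finitely many open sets on which $\Gt$ has an equation, and adjoin $n_i$-th roots of
these equations. Resolving singularities, we get a cover $Y'\to\tilde Y$ on which $\Gt$
pulls back to $n_i\Gamma'$, for an effective Cartier divisor $\Gamma'$. Define
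\[
	V'=\ker\bigl(V_{Y'}\to M|_{\Gamma'}\bigr).
\]
This is the kernel of a surjection onto a line bundle on a Cartier divisor. It is
therefore locally free, and it satisfies (b) and (c). By Riemann--Roch for the
inclusion of $\Gamma'$,
\[
	2\ch_2(V')-2\ch_2(V)=-\frac{2\deg M}{n_i}+\frac{\Gt^2}{n_i^2}
	\geq 2\varepsilon-\varepsilon^2-o(1),
\]
which proves (a).
\end{proof}

\subsection{A subsheaf of small corank}\label{subsec:bog}

The gain in Lemma~\ref{lem:modif} is linear in $\varepsilon$, while the loss is
quadratic. The loss therefore disappears if we spread a fixed total weight over many
curves.

\begin{proposition}\label{prop:tangent}
There is a subsheaf of $E$, of corank at most $1+2c$, that is tangent to $C_i$ for
infinitely many $i$.
\end{proposition}

\begin{proof}
Let $y$ be the least integer greater than $1+2c$, and put $\sigma=y-1-2c>0$. Note that
$y\geq 2$, since $c_2>0$.

\emph{Step 1: choice of a subsequence.}
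There is an integer $a>0$ such that $\shF(aH)$ is generically generated by its global
sections, for every saturated $\shF\subseteq E$ with $\deg\shF\geq-y$. Indeed, $H$ is
ample on the canonical model of $X$. The direct images of these sheaves on that model
are saturated subsheaves of a fixed sheaf, with slopes bounded below, so they form a
bounded family by Grothendieck's lemma \cite[Lemma~1.7.9]{HL}.

Let $I_i\subseteq W=H^0(X,E(aH))$ be the subspace of sections tangent to $C_i$. Choose a
subspace $I$ that is maximal among those contained in infinitely many $I_i$, and discard
the indices with $I\not\subseteq I_i$. A subspace strictly larger than $I$ lies in only
finitely many $I_i$. We can thus select a subsequence inductively, so that each new
$I_i$ contains none of the intersections of earlier ones that differ from $I$. Then any
$h=\dim W+1$ of the $I_i$ intersect exactly in $I$.

It now suffices to find a saturated $\shF\subseteq E$, of corank less than $y$ and degree
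at least $-y$, that is tangent to $h$ of the curves. For then
$H^0(X,\shF(aH))\subseteq I$, and the image of $I\otimes\shO_X(-aH)\to E$ has the
required properties.

\emph{Step 2: modification.}
Let $m$ be a large integer, and put $\varepsilon=(y-1)/m$. Starting from $E$, apply
Lemma~\ref{lem:modif} $m$ times, along distinct curves that we renumber as
$C_1,\dotsc,C_m$. Put $w_i=\bar d_i/n_i\leq\varepsilon$. We obtain a cover $Y$ and a
locally free sheaf $V\subseteq\pi^*E$ with $\deg V=-1-\sum w_i\geq-y$ and
\[
	2\ch_2(V)\geq 1-2c+2(y-1)-\frac{2(y-1)^2}{m}\geq y+\frac{\sigma}{2}.
\]
After a further pullback, we may assume that $K(Y)/K(X)$ is Galois.

Curves contracted by $\pi$ have degree zero. By (b) and (c), the localizations of $V$
along the remaining curves are permuted by the Galois group. The degree of a saturated
subsheaf of $V$ is therefore a Galois-invariant function of its generic fiber. It
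follows that the Harder--Narasimhan filtration of $V$ is generically defined over
$K(X)$. For a saturated $\shF\subseteq E$, write $\shF_V$ for the saturated subsheaf of
$V$ that it determines. By (c), we have
\begin{equation}\label{eq:degrees}
	\deg\shF_V=\deg\shF-\sum_{i\notin J}w_i,\qquad
	\deg(V/\shF_V)=\deg(E/\shF)-\sum_{i\in J}w_i,
\end{equation}
where $J$ is the set of $i\leq m$ such that $\shF$ is tangent to $C_i$.

\emph{Step 3: Bogomolov's inequality.}
Let the Harder--Narasimhan quotients of $V$ have ranks $r_j$ and slopes
$-\mu_1>\dotsb>-\mu_l$. By \eqref{eq:slopes} and \eqref{eq:degrees}, all $\mu_j$ are
nonnegative, and $\sum r_j\mu_j=-\deg V\leq y$. Applying Bogomolov's inequality and the
Hodge index theorem to each quotient, we get
\[
	y+\frac{\sigma}{2}\leq 2\ch_2(V)\leq\sum_j r_j\mu_j^2\leq\mu_l\,y.
\]
Thus $\mu_l\geq 1+\sigma/(2y)$, and so $r_l<y$. Write the last quotient as $V/\shF_V$.
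Then $\shF$ has corank $r_l<y$, and $\deg\shF\geq\deg\shF_V\geq\deg V\geq-y$. Finally,
\[
	-1-\varepsilon|J|\leq\deg(V/\shF_V)=-r_l\mu_l\leq-1-\frac{\sigma}{2y}.
\]
Hence $|J|\geq\sigma m/\bigl(2y(y-1)\bigr)$. Since $h$ was fixed before $m$, we have
$|J|\geq h$ once $m$ is large enough.
\end{proof}

\subsection{First integrals}\label{subsec:integrals}

From now on, intersection numbers have their usual meaning. The next step is
Jouanolou's argument \cite{Jou}; we include it because our derivations act on the
ground field.

\begin{proposition}\label{prop:field}
There is a subfield $k\subseteq L\subseteq K(X)$, finitely generated over $k$ and with
$\trdeg(L/k)\leq 1+2c_2/c_1^2$, such that the valuation $\ord_{C_i}$ is nontrivial on $L$
for infinitely many $i$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:tangent}, after passing to a subsequence, there are derivations
$v_1,\dotsc,v_s\in\Der_kK(X)$ that span a subspace of codimension at most $1+2c$, and
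that are regular along and tangent to every $C_i$. Choose $K_0\subseteq K$, finitely
generated over $k$ and with algebraic closure $K$, over which $X$ and the $v_j$ are
defined. Let $L\subseteq K_0(X)$ be the common kernel of the $v_j$. Algebraically
independent elements have linearly independent differentials, so
$\trdeg(L/k)\leq 1+2c$.

Suppose that $\ord_{C_i}$ is trivial on $L$ for infinitely many $i$. Choose a smooth
morphism of smooth $k$-varieties that realizes $L\subseteq K_0(X)$. Almost every $C_i$
determines a prime divisor on its source, and each divisor comes from only finitely many
$i$. Infinitely many of these divisors then meet the generic fiber. Let $Z$ be a smooth
projective compactification of that fiber over $L$. It carries infinitely many prime
divisors $Z_i$ along which the rational vector fields $v_j$ are regular and tangent.

Consider the rational $1$-forms $\omega$ on $Z$ that are locally the sum of a regular
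form and a finite combination $\sum a_i\,du_i/u_i$, where $a_i\in L$ and $u_i$ is a local
equation of $Z_i$. Such a form exists whenever $\sum a_ic_1(Z_i)=0$ in the
finite-dimensional space $H^1(Z,\Omega^1_{Z/L})$. These forms thus make up an
infinite-dimensional $L$-vector space. Now $d\omega$ is a regular $2$-form, and by
tangency the poles of $\omega(v_j)$ are bounded by those of $v_j$. Both $d\omega$ and
$\omega(v_j)$ therefore lie in finite-dimensional spaces. Consequently, the subspace
$\Lambda$ of closed forms with $\omega(v_j)=0$ for all $j$ is infinite-dimensional.

Let $\omega_1,\dotsc,\omega_r\in\Lambda$ be a maximal set of forms that are linearly
independent over $K_0(X)$. Any $\omega\in\Lambda$ can be written as $\sum b_l\omega_l$,
and
\[
	0=v_j\mathbin{\lrcorner}d\omega=\sum_l v_j(b_l)\,\omega_l.
\]
Thus all $b_l$ belong to $L$, and $\dim_L\Lambda=r$. This is a contradiction.
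\end{proof}

\section{Descent of the surface}

We now show that a field $L$ as in Proposition~\ref{prop:field} forces $X$ to descend.
A sequence of irreducible curves in an irreducible variety is \emph{generic} if each
proper closed subset contains only finitely many of its terms. Any sequence of
irreducible curves has a subsequence that is generic in its Zariski closure: take a
minimal closed set that contains infinitely many terms.

\subsection{Maps of small degree}\label{subsec:small}

We need the following form of the geometric Mordell conjecture, due to Szpiro; see
\cite{EV}. For $\gamma\geq 2$, there is a constant $c(\gamma)$ with this property.
Consider a family of stable curves of genus $\gamma$ over a smooth projective curve of
genus $q$, with smooth generic fiber and $s$ singular fibers. Then the relative
dualizing sheaf has degree at most $c(\gamma)(q+s)$ on any section. (For isotrivial
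families, this follows from the Hurwitz formula after an \'etale base change.)

\begin{lemma}\label{lem:small}
Let $Z$ be an embedded projective variety over $K$, and let $h_i\colon\Ct_i\to Z$ be
morphisms of degree $o(d_i)$. Suppose that the images of $(f_i,h_i)$ form a generic
sequence in a subvariety $\Gamma\subseteq X\times Z$. Then $\Gamma$ is the product of $X$
and a subvariety of $Z$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma\to Z$ is surjective, and we have to exclude relative
dimension $0$ and $1$. In the first case, $\shO_Z(1)$ is big on $\Gamma$, which gives the
contradiction $d_i=O(\deg h_i)$.

In the second case, the components of the general fibers sweep out $X$, and so have
geometric genus $\gamma\geq 2$. Choose a projective, generically finite surjection
$Z'\to Z$ and a stable curve $S\to Z'$ of genus $\gamma$, with smooth generic fiber, such
that $S$ is birational to a component of $\Gamma\times_ZZ'$ dominating $\Gamma$. Outside
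a hypersurface section of $Z$, the map $Z'\to Z$ is finite \'etale and $S\to Z'$ is
smooth.

For large $i$, the curve $\Ct_i$ lifts to $S$ after passing to a finite cover $C_i'$ of
bounded degree. This cover is branched at $O(\deg h_i)$ points, so its genus is
$o(d_i)$. The family $S\times_{Z'}C_i'$ has $o(d_i)$ singular fibers. By the inequality
above, $\omega_{S/Z'}$ has degree at most $o(d_i)$ on $C_i'$. But
$\omega_{S/Z'}\otimes\shO_Z(a)$ is big for large $a$, and the $C_i'$ form a generic
sequence in $S$. Their degree with respect to an ample line bundle on $S$ is therefore
$o(d_i)$. Since $S$ maps rationally to $X$, we get $d_i=o(d_i)$, which is absurd.
\end{proof}

\subsection{The descent theorem}

Here is the main result of this section.

\begin{theorem}\label{thm:descent}
Let $k\subseteq L\subseteq K(X)$ be finitely generated over $k$, of transcendence degree
$\rho$. If every $\ord_{C_i}$ is nontrivial on $L$, then $X$ can be defined over an
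algebraically closed field $k\subseteq k'\subseteq K$ with $\trdeg(k'/k)\leq\rho-2$.
\end{theorem}

The proof occupies the rest of the section. Let $k'$ be the field of those elements of
$K$ that are algebraic over $L$. Then $\rho=\trdeg(k'/k)+\trdeg(k'L/k')$. Replacing $k$
by $k'$ and $L$ by $k'L$, we may assume that
\begin{equation}\label{eq:closed}
	\text{every element of $K$ that is algebraic over $L$ lies in $k$.}
\end{equation}
We have to show that $\trdeg(L/k)\geq 2$, and that $X$ can be defined over $k$. The
symbols $\Theta$, $E$ and $E_i$ now refer to the new field $k$.

Choose a projective model $Q\subseteq\PP^N_k$ of $L$, and let
$\phi\colon X\dashrightarrow Q_K$ be the resulting rational map. The center of
$\ord_{C_i}$ on $Q$ is a subvariety $D_i\neq Q$, and $k(D_i)\subseteq K(C_i)$. Its base
change $D_{i,K}$ contains $\phi(C_i)$, but not $\phi(X)$. For fixed $\delta$ and all
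large $i$,
\begin{equation}\label{eq:unbounded}
	\text{$\phi(C_i)$ lies in no subvariety of $D_{i,K}$ of degree at most $\delta$.}
\end{equation}
Indeed, such a subvariety is cut out set-theoretically by hypersurfaces of degree
$\delta$. One of them does not contain $\phi(X)$, and its pullback contains $C_i$; this
bounds $d_i$. In particular, $D_i$ is not a point, and so $\dim Q\geq 2$.

The following lemma fibers $D_i$ by varieties of bounded degree. Its proof is in
\S\ref{subsec:proof}.

\begin{lemma}\label{lem:leaves}
After passing to a subsequence, there are integers $p$ and $\delta$, and subfields
$k\subseteq M_i\subseteq k(D_i)$ that are algebraically closed in $k(D_i)$, with the
following properties.
\begin{enumerate}
\item[(a)] The closure $P_i\subseteq\PP^N_{M_i}$ of the generic fiber of $D_i$ over $M_i$
has dimension $p$ and degree at most $\delta$.
\item[(b)] Let $R_i$ be the quotient of $E_i$ by the subbundle of derivations that vanish
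on $M_i$. Then $\deg R_i\leq o(d_i)$.
\end{enumerate}
\end{lemma}

\subsection{Constant curves}

We show next that $\Ct_i$ covers a curve defined over $k$, and that few of the branch
points are transcendental over $k$.

\begin{lemma}\label{lem:constant}
For large $i$, we have $\trdeg(M_i/k)=1$. Moreover, there are numbers $e_i=o(d_i)$ such
that any $b\in K(C_i)\setminus K$ that is algebraic over $M_i$ has at most $e_i$ critical
points on $\Ct_i$ with critical value in $K\setminus k$.
\end{lemma}

\begin{proof}
If $M_i\subseteq K$, then $P_i\otimes_{M_i}K$ contains $\phi(C_i)$, contrary to
\eqref{eq:unbounded}. Thus $M_i\not\subseteq K$, which means that $T_{\Ct_i}\to R_i$ is
nonzero. Let $e_i$ be the length of the torsion in its cokernel, and let $R_i'$ be the
cokernel modulo torsion. Then
\[
	\deg R_i=2-2g_i+e_i+\deg R_i'.
\]
Being a quotient of $\Theta\otimes\shO_{\Ct_i}$, the bundle $R_i'$ has nonnegative
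degree. So $e_i$ and $\deg R_i'$ are both $o(d_i)$.

Let $\shF\subseteq E$ be the subsheaf of derivations that vanish on $L$. On a dense open
set $X^\circ$, the map $\shF\to\Theta\otimes\shO_X$ is a map of bundles of constant rank.
Let $G_x\subseteq\Theta$ be its image at $x\in X^\circ$, and let $\Theta_0$ be the span of
all the $G_x$. An element of $K$ that is killed by $\Theta_0$ is killed by
$\Der_LK(X)$. It is thus algebraic over $L$, and lies in $k$ by \eqref{eq:closed}.

The sheaf $\shF$ is tangent to $C_i$. To see this, choose $0\neq u\in L$ with
$\ord_{C_i}u\neq 0$, and take the residue along $C_i$ in the identity $v(u)/u=0$. The
derivations of $K(C_i)$ induced by $\shF$ vanish on $k(D_i)$, hence on $M_i$. Therefore
$G_x$ maps to zero in the fiber of $R_i'$ at a general point $x$ of $C_i$.

We claim that $\Theta_0\otimes\shO_{\Ct_i}\to R_i'$ is zero for large $i$. If not, its
image has a fixed positive rank along a subsequence. The image has degree at most
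$\deg R_i'=o(d_i)$, because $R_i'$ is globally generated. The kernels thus define maps
$h_i$ of degree $o(d_i)$ from $\Ct_i$ to a Grassmannian of proper subspaces of
$\Theta_0$, with $G_x\subseteq h_i(x)$. This inclusion is a closed condition over
$X^\circ$. By Lemma~\ref{lem:small}, applied to a subsequence, a single proper subspace
of $\Theta_0$ contains every $G_x$. This contradicts the definition of $\Theta_0$.

By the claim, each $\partial\in\Theta_0$ extends to a derivation of $K(C_i)$ that vanishes
on $M_i$. Any two elements of $M_i$ satisfy a nonzero polynomial relation over $K$. Choose
one with as few monomials as possible, and with one coefficient equal to $1$. Applying the
extended derivations, we find that $\Theta_0$ kills all the coefficients. The relation is
therefore defined over $k$, and so $\trdeg(M_i/k)=1$.

Now let $b$ be as in the statement. A derivation vanishes on $M_i$ if and only if it
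vanishes on $b$. Away from the poles of $b$, we may therefore identify $R_i$ with the image
of the map $E_i\to\shO_{\Ct_i}$, $v\mapsto v(b)$. Suppose that $b(x)\in K\setminus k$. Pick
$\partial\in\Theta$ with $\partial(b(x))\neq 0$, and lift it to a local section $v$ of $E_i$
that preserves the maximal ideal at $x$. Then $v(b)(x)=\partial(b(x))\neq 0$, and so
$R_i=\shO_{\Ct_i}$ near $x$. If $x$ is a critical point of $b$, the map
$T_{\Ct_i}\to R_i$ consequently vanishes at $x$. There are at most $e_i$ such points.
\end{proof}

\subsection{A constant cover}

We can now finish the proof of Theorem~\ref{thm:descent}, by dominating $X$ with a variety
defined over $k$. We may assume that $r=\trdeg(K/k)$ is positive.

\emph{Step 1: a correspondence.}
Let $\mathcal C$ be the Chow scheme over $k$ of effective $p$-cycles on $Q$ of degree at
most $\delta$. The point $P_i\in\mathcal C(M_i)$ defines a map $\Ct_i\to\mathcal C_K$. After
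passing to a subsequence, the images of the $\Ct_i$ form a generic sequence in a subvariety
$X'\subseteq X\times\mathcal C_K$. The image of $\Ct_i$ in $\mathcal C_K$ is defined over
$k$, since $M_i$ has transcendence degree one and is not contained in $K$. The image of $X'$
is therefore of the form $B_K$, for a subvariety $B\subseteq\mathcal C$.

The map $X'\to B_K$ is generically finite. Indeed, for $(x,P)\in X'$ with $\phi$ defined at
$x$, the point $\phi(x)$ lies on the support of $P$. Let $(x,P)$ be a general point on the
image of $\Ct_i$. Near $x$, the set $\phi^{-1}(P)$ is contained in $\phi^{-1}(D_{i,K})$,
which agrees with $C_i$ there. By \eqref{eq:unbounded}, it does not contain $C_i$. So
$(x,P)$ is isolated in its fiber.

\emph{Step 2: a family of covers of $\PP^r$.}
Let $K_0\subseteq K$ be a finite extension of $k(\PP^r)$ over which $X$ and $X'$ are defined.
Replace $B$ by a smooth $k$-variety whose function field is the algebraic closure of $k(B)$
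in $K_0(X')$. Let
\[
	\mathcal Y\to B\times\PP^r
\]
be the normalization in $K_0(X')$; it is finite, say of degree $n$. By purity, it is
\'etale outside its reduced branch divisor $\Delta$. After shrinking $B$, we may assume the
following: $B$ is quasi-finite over $\mathcal C$; the map $\mathcal Y\to B$ is flat, with
geometrically integral and normal fibers; and each $\Delta_b$ is a reduced hypersurface,
equal to the branch locus of $\mathcal Y_b\to\PP^r$. Sending $b$ to $\Delta_b$ defines a
morphism $h$ from $B$ to a projective space of hypersurfaces.

The base change $\mathcal Y_K=\mathcal Y\times_{\PP^r}\operatorname{Spec}K$ is finite over
$B_K$, and one of its components is birational to $X'$. For large $i$, the generic point of
$C_i$ thus defines a point of $\mathcal Y_K$. Its image in $B$ is the generic point of a curve
$B_i$, with $k(B_i)$ algebraic over a subfield of $M_i$. Let $\Bt_i$ be the normalization of
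$B_i$, and let $\deg_ih$ be the degree of $h$ on the smooth completion of $\Bt_i$.

\emph{Step 3: the map $h$ has small degree.}
The variety $\mathcal Y_i=\mathcal Y\times_B\Bt_i$ is normal and irreducible. Its base change
to $K$ is therefore a disjoint union of at most $n$ smooth curves, conjugate over
$k(\PP^r)$, and one of them is an open subset of $\Ct_i$.

The branch locus of $\mathcal Y_i\to\Bt_i\times\PP^r$ is the pullback of $\Delta$. This
divisor is reduced, and contains no fiber $\{b\}\times\PP^r$. Its geometric generic fiber
over $\PP^r$ thus consists of $\deg_ih$ distinct points of $\Bt_i(K)\setminus\Bt_i(k)$. Each
of these points is a branch point for one of the conjugate curves. By
Lemma~\ref{lem:constant}, applied to a nonconstant function on $B_i$, the curve $\Ct_i$ has at
most $e_i$ branch points of this kind; the same then holds for its conjugates. Hence
$\deg_ih\leq ne_i$, and $h$ has degree at most $n^2e_i=o(d_i)$ on $\Ct_i$.

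\emph{Step 4: conclusion.}
Let $Z$ be the closure of $h(B)$. By Lemma~\ref{lem:small}, the rational map
$X'\dashrightarrow X\times Z_K$ is dominant. As $Z(k)$ is dense in $Z_K$, there is a point
$z\in Z(k)$ such that some component of the fiber of $\mathcal Y_K$ over $z$ dominates $X$.
The hypersurface $z\subseteq\PP^r_k$ does not contain the generic point of $\PP^r$, so this
fiber is a finite \'etale cover of $h^{-1}(z)_K$. In characteristic zero, such a cover is
defined over $k$ \cite[XIII, 4.6]{SGA1}. We conclude that there are a variety $W$ over $k$
and a dominant rational map $W_K\dashrightarrow X$.

Spread $X$ out to a family of minimal surfaces $X_t$ over a $k$-variety $T$. For general
$t\in T(k)$, the surface $X_t$ is dominated by $W$. By the Iitaka--Severi theorem
\cite{Mae,HM}, a fixed variety dominates only finitely many varieties of general type, up
to birational equivalence. The classifying map from $T$ to the moduli space is therefore
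constant, and $X$ can be defined over $k$. \qed

\subsection{Proof of the lemma}\label{subsec:proof}

It remains to prove Lemma~\ref{lem:leaves}. Let $\Dt_i\to D_i$ be a projective resolution
of singularities. The inclusion $k(D_i)\subseteq K(C_i)$ gives a dominant morphism of
$k$-schemes $\gamma_i\colon\Ct_i\to\Dt_i$. The function
$\mathscr L\mapsto\deg\gamma_i^*\mathscr L$ is nonnegative on effective divisors, and is
thus a movable class on $\Dt_i$. We take slopes with respect to it. Note that
$\lambda_i=\deg\gamma_i^*\shO(1)=O(d_i)$.

Pass to a subsequence along which $\dim D_i$ is constant, and along which the
Harder--Narasimhan slopes of $T_{\Dt_i}$, repeated according to rank and divided by $d_i$,
converge in $[-\infty,\infty]$. Let $p$ be the number of positive limits. For large $i$,
the filtration has a term $\shP_i$ of rank $p$, and
\[
	\deg\bigl(T_{\Dt_i}/\shP_i\bigr)\leq o(d_i).
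\]
If $p=0$, put $M_i=k(D_i)$. If $p>0$, then $\mu_i=\mu_{\min}(\shP_i)\geq\eta d_i$ for a
fixed $\eta>0$. The Lie bracket $\bigwedge^2\shP_i\to T_{\Dt_i}/\shP_i$ then vanishes,
because $2\mu_i$ exceeds the maximal slope of the target. Thus $\shP_i$ is a foliation. A
foliation with positive minimal slope for some movable class has algebraic leaves, by
Campana and P\u{a}un \cite[Theorem~1.1]{CP}. Let $M_i$ be its field of rational first
integrals. In both cases, the generic fiber of $\shP_i$ is $\Der_{M_i}k(D_i)$.

\emph{Proof of} (b).
Let $\mathscr R=T_{\Dt_i}/\shP_i$. In characteristic zero, derivations extend along field
extensions, so $E_i\to\gamma_i^*\mathscr R$ is generically surjective. Its image modulo
torsion is $R_i$. We get a nonzero map $\det R_i\to\gamma_i^*\det\mathscr R$, and hence
$\deg R_i\leq\deg\mathscr R\leq o(d_i)$.

\emph{Proof of} (a).
We may assume that $p>0$. Fix $i$, and consider
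\[
	\shS=H^0\bigl(\PP^N,\shO(m)\bigr)\otimes\shO_{\Dt_i}.
\]
A local section of $\shS$ is a form of degree $m$ that depends on a point $q\in\Dt_i$. Let
$\shS^j$ be the saturated subsheaf of forms whose restriction to the leaf through $q$
vanishes to order at least $j$ at $q$, for general $q$. The filtration stabilizes at the
subsheaf $\shS^\infty$ of forms that vanish on the leaf. The quotient $\shS/\shS^\infty$ is
globally generated, and so has nonnegative degree. Its rank is the value at $m$ of the
Hilbert function of $P_i$.

Differentiating a form $j$ times along local sections of $\shP_i$, and then evaluating at
$q$, gives an injection
\[
	\shS^j/\shS^{j+1}\hookrightarrow\bigl(\Sym^j\shP_i\bigr)^{\vee}\otimes\shO(m).
\]
The left-hand side therefore has slope at most $m\lambda_i-j\mu_i$, and its rank $r_j$ is at
most $\binom{j+p-1}{p-1}$. Adding up degrees, we obtain
\[
	\sum_j j\,r_j\leq\frac{m\lambda_i}{\mu_i}\sum_j r_j.
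\]
The indices $j\leq J=\lfloor 2m\lambda_i/\mu_i\rfloor$ thus account for at least half of
$\sum r_j$, and so $\sum r_j\leq 2\binom{J+p}{p}$. Letting $m\to\infty$, we conclude that
\[
	\deg P_i\leq 2\,(2\lambda_i/\mu_i)^p.
\]
This is bounded independently of $i$. \qed

\section{Several consequences}

\subsection{Algebraic quasi-hyperbolicity}

We first deduce the theorem in the introduction.

\begin{theorem}\label{thm:main}
Let $X$ be a minimal complex surface of general type that is not algebraically
quasi-hyperbolic. Then $\tau(X)\leq 2c_2/c_1^2-1$.
\end{theorem}

\begin{proof}
Put $k=\bar{\QQ}$, and choose a model of $X$ over an algebraically closed field
$K\subseteq\CC$ of finite transcendence degree. By assumption, there are complex curves on
$X$ with $d_i/(g_i+1)\to\infty$. Spreading out each normalization map over a $K$-variety,
and specializing to a general $K$-point, we get curves over $K$ with the same degree and
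genus. Now apply Proposition~\ref{prop:field}, pass to a subsequence, and apply
Theorem~\ref{thm:descent}.
\end{proof}

\subsection{Moduli spaces}\label{subsec:moduli}

Let $\mathcal M$ be Gieseker's moduli space of surfaces of general type with given $c_1^2$
and $c_2$. It is defined over $\QQ$, and the point $[X]$ lies on a $\bar{\QQ}$-subvariety of
dimension at most $\tau(X)$. Theorem~\ref{thm:main} therefore gives the following.

\begin{corollary}\label{cor:locus}
The surfaces that are not algebraically quasi-hyperbolic lie in a countable union of
subvarieties of $\mathcal M$ of dimension at most $2c_2/c_1^2-1$. In any irreducible family
whose image in $\mathcal M$ has larger dimension, a very general member is algebraically
quasi-hyperbolic.
\end{corollary}

By Noether's inequality $c_2\leq 5c_1^2+36$, the bound is at most $9+72/c_1^2\leq 81$. For
whole components of $\mathcal M$, far fewer moduli suffice.

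\begin{corollary}
Let $\mathcal M_0$ be an irreducible component of $\mathcal M$. Suppose that
$\dim\mathcal M_0\geq 3$ and $c_1^2\geq 7$, or that $\dim\mathcal M_0\geq 2$ and
$c_1^2\geq 25$. Then a very general surface in $\mathcal M_0$ is algebraically
quasi-hyperbolic, and so has only finitely many rational and elliptic curves.
\end{corollary}

\begin{proof}
Suppose not. By deformation theory and Corollary~\ref{cor:locus},
\[
	\frac{(5c-7)\,c_1^2}{6}=-\chi(T_X)\leq\dim\mathcal M_0\leq 2c-1.
\]
If $\dim\mathcal M_0\geq 2$, then $c\geq 3/2$, and hence $c_1^2\leq(12c-6)/(5c-7)$. The
right-hand side decreases with $c$, and equals $24$ at $c=3/2$. If $\dim\mathcal M_0\geq 3$,
then $c\geq 2$, and so $c_1^2\leq 6$.
\end{proof}

\subsection{Hypersurface sections}\label{subsec:hyp}

We return to the families from which we started.

\begin{corollary}
Let $Y$ be a smooth complex projective threefold with a very ample line bundle
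$\shO_Y(1)$. Let $d$ be sufficiently large; for $\PP^3$ with its hyperplane bundle,
$d\geq 14$ suffices. In any irreducible family of smooth members of $|\shO_Y(d)|$ with at
least two moduli, a very general member is algebraically quasi-hyperbolic.
\end{corollary}

\begin{proof}
For large $d$, the canonical bundle is ample, and both $c_1^2$ and $c_2$ are asymptotic to
$d^3\deg Y$. Thus $2c-1<2$, and Corollary~\ref{cor:locus} applies. For $Y=\PP^3$, we have
$c=(d^2-4d+6)/(d-4)^2$, which is less than $3/2$ for $d\geq 14$.
\end{proof}

For surfaces of degree $5$, $6$ and $7$ in $\PP^3$, which have $40$, $68$ and $104$ moduli,
the bound in Corollary~\ref{cor:locus} is $21$, $8$ and $5$, respectively.

\section{Notation used in the paper}

\subsection{Curves and derivations}

The surface $X$ has canonical divisor $H=K_X$ and Chern ratio $c=c_2/c_1^2$. The curve $C_i$
has degree $d_i=H\cdot C_i$, and its normalization $\Ct_i$ has genus $g_i$. The symbols $O$
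and $o$ refer to the limit $i\to\infty$. We write $\Theta=\Der_k(K)$. The sheaves of
$k$-linear derivations of $X$ and $\Ct_i$ are $E$ and $E_i$, and $N_i$ is the cokernel of
$E_i\to f_i^*E$ modulo torsion. The center of $\ord_{C_i}$ on the model $Q$ of $L$ is $D_i$.

\end{document}
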